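# INVARIANT MEASURES AND MIXING FOR STOCHASTIC WAVE EQUATIONS UP TO THE CRITICAL EXPONENT

Claude

*Autonomous unpublished manuscript*

The damped wave equation with additive white-in-time noise is considered in a bounded three-dimensional domain. The damping may be arbitrarily weak, and the nonlinearity may grow at any rate up to and including the critical fifth power. First the Strichartz norm of a solution to the deterministic quintic equation is bounded by a power of its energy. Global solutions of the stochastic equation are then constructed. If the noise acts on sufficiently many low modes, a unique invariant measure is shown to attract all transition probabilities at a stretched exponential rate. Below the fifth power the rate is exponential for polynomially nondegenerate noise. Two examples are given.

**1. Introduction.** A randomly forced nonlinear vibration in a smooth bounded domain $\mathcal D\subset\mathbf R^3$ can be modeled by

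$$\partial_t^2u=\Delta u-2\alpha\,\partial_tu-f(u)+B\dot W,\qquad u|_{\partial\mathcal D}=0.\tag{1.1}$$

Here $\alpha>0$, $W$ is a cylindrical Wiener process on $L^2(\mathcal D)$, and $B$ is a Hilbert–Schmidt operator. Chow ([9], Theorem 7.1) proved exponential convergence to a unique invariant measure when the nonlinear terms are globally Lipschitz, with constants that are small relative to the damping. He left polynomial nonlinearities as an open problem.

Invariant measures for such nonlinearities are constructed in [3, 7]. Martirosyan [16] proved uniqueness and exponential mixing for subcubic $f$ and nondegenerate noise. Recently Liu and Lu [14] treated $f(u)=u^3$ on the torus with highly degenerate noise. The cubic equation with bounded, localized noise is studied in [15]. For the quintic equation with white-in-time noise, global solutions are known on the whole space and the torus [6]. To our knowledge, uniqueness of the invariant measure for (1.1) has not been proved for any power greater than three.

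As a simple example, take $f(u)=|u|^{p-1}u$. By Gronwall's lemma, the separation of two solutions is governed by $\int\|u\|_{L^{3(p-1)}}^{p-1}dt$. Sobolev's inequality bounds the integrand by the energy only if $p\le3$. For $3<p<5$ one can use Strichartz estimates. At $p=5$ the dilation $u\mapsto r^{1/2}u(rt,rx)$ preserves the energy, and solutions may concentrate at arbitrarily small scales. In $\mathbf R^3$, Bahouri and Gérard [1] bounded the Strichartz norm by a function of the energy $\mathcal E$, and Tao [20] obtained a bound of the form $\exp(C(1+\mathcal E)^C)$. A bound on the torus follows [18]. With Dirichlet conditions global solutions exist [8], but whether any such bound holds is stated as an open problem in [17]; see also [12]. Moreover, a bound of Tao's size would not suffice here, since the energy of (1.1) is only known to have exponential tails. We shall prove a polynomial bound and use it to treat the whole range $p\le5$.

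**2. Summary of results.** In Section 3 we count the points at which a quintic wave can concentrate. The argument combines the dilation identity (see [19]) with induction on the energy in the spirit of [5, 20]. Lorentz transformations were used to lower the energy by Kenig and Merle [13]. The new point is to optimize over all frames, positions and scales at once, so that the energy drops by a factor instead of a small increment. Section 4 deduces the polynomial Strichartz bound, Theorem 4.1.

Global solutions and their moments are obtained in Section 5. In Section 6 we show, using Ball's energy method [2], that large values of the solution contribute little to time averages. Section 7 applies a finite-dimensional feedback and Girsanov's theorem, a familiar device [10, 16].

The main result is Theorem 8.1, whose proof uses the weighted norm of Hairer and Mattingly [11]. It gives a unique invariant measure and convergence at the rate $\exp(-\nu t^\theta)$ in the energy topology, for every $\alpha>0$ and up to quintic growth, with only finitely many forced modes. We obtain $\theta=1$ if the growth is at most cubic, or if it is subquintic and the noise is polynomially nondegenerate. Section 9 contains two examples.

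We do not know whether $\theta=1$ in the remaining cases. We treat only additive noise, whereas [9] allows small multiplicative noise, and we force more modes than [14] needs for the cubic equation.

**3. Concentration of energy.** In this section $c,C$ are absolute constants, $y=(t,x)\in\mathbf R^{1+3}$, $\partial=(\partial_t,\nabla)$ and $m=\operatorname{diag}(1,-1,-1,-1)$. Closed Euclidean balls in $\mathbf R^4$ are denoted by $\mathbb B(y,r)$. Let $u\in C^{1,1}(\mathbb B(0,1))$ solve

$$\partial_\mu(G^{\mu\nu}\partial_\nu u)+u^5=h,\tag{3.1}$$

where $G$ is symmetric and Lipschitz. We assume that, for all $y$ and all $s>0$,

$$|G-m|\le\varepsilon,\qquad\int_{\mathbb B(y,s)\cap\mathbb B(0,1)}\Big\{|\partial G||\partial u|^2+|h|\big(|\partial u|+s^{-1}|u|+s^{-3/2}\big)\Big\}\le\varepsilon.\tag{3.2}$$

The energy and momentum densities are $e=\frac12|\partial u|^2+\frac16u^6$ and $\mathbf p=-\partial_tu\,\nabla u$.

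PROPOSITION 3.1 (Number of concentration points). *There are absolute constants $K,L_0$ with the following property. Let $L\ge L_0$, $\varepsilon=L^{-K}$ and $\int_{|x|\le1}e(0,x)\,dx\le L$. Suppose that $y_1,\dots,y_J\in\mathbb B(0,10^{-3})$ and $\ell_j\in(0,\frac12]$ satisfy*

$$\ell_j\le|y_i-y_j|\quad(i\ne j),\qquad\int_{\mathbb B(y_j,s)}u^6\,dy\ge L^{-1}s^4\ell_j^{-3}\quad(0<s\le\ell_j).\tag{3.3}$$

*Then $J\le L^K$.*

We need some notation and two lemmas. Put

$$T^\mu_\nu[G]=G^{\mu\rho}\partial_\rho u\,\partial_\nu u-\delta^\mu_\nu\big(\tfrac12G^{\rho\sigma}\partial_\rho u\,\partial_\sigma u-\tfrac16u^6\big).$$

If $w$ differs from $u$ by a constant, then

$$\begin{aligned}\partial_\mu T^\mu_\nu[G]&=h\,\partial_\nu u-\tfrac12(\partial_\nu G^{\rho\sigma})\partial_\rho u\,\partial_\sigma u,\\ \partial_\mu(wG^{\mu\nu}\partial_\nu u)&=G^{\mu\nu}\partial_\mu u\,\partial_\nu u-u^5w+hw.\end{aligned}\tag{3.4}$$

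For $G=m$ and $h=0$, the first identity reads $\partial_te+\operatorname{div}\mathbf p=0$ and $\partial_t\mathbf p+\operatorname{div}S=0$, where

$$S=\nabla u\otimes\nabla u+\big\{\tfrac12(\partial_tu)^2-\tfrac12|\nabla u|^2-\tfrac16u^6\big\}\mathrm{Id}.$$

A future-directed unit timelike vector $U$ defines a *frame*, namely the coordinates given by the Lorentz boost taking $U$ to $(1,0)$. Let $\mathbb B_U(y,r)$ be the Euclidean ball in that frame. Its section through $y$ at constant frame time is the *disc* $\Sigma=\Sigma(y,U,r)$. The disc is *admissible* if $U^0\le L^{11}$ and $\mathbb B_U(y,r)\subset\mathbb B(0,1)$.

Let $V$ be another such vector, with coordinates $\gamma'(1,\mathbf v)$ in the frame $U$. The Euclidean norms of the two frames differ by a factor of at most $2\gamma'$. The flux of $T^\mu_\nu[m]V^\nu$ through $\Sigma$ is

$$\mathcal E(\Sigma,V)=\int_\Sigma\gamma'(e-\mathbf v\cdot\mathbf p)\,dx,$$

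computed in the frame $U$. We call $\mathcal E(\Sigma)=\mathcal E(\Sigma,U)$ the energy of the disc. Since $|\mathbf p|\le\frac12|\partial u|^2$,

$$\gamma'(e-\mathbf v\cdot\mathbf p)\ge\max\{\gamma'u^6/6,\ e/(2\gamma')\}.\tag{3.5}$$

Energies and conditions (3.2), (3.3) are invariant under $u\mapsto r^{1/2}u(r\,\cdot)$. A change to a frame with $U^0\le L^{11}$ preserves the form of (3.1) and multiplies $\varepsilon$ by at most $CL^C$. We write $\varepsilon'$ for any quantity bounded by $CL^C\varepsilon$, and take $K$ so large that all of them are at most $L^{-100}$.

LEMMA 3.2 (Comparison of discs). *Let $\Sigma=\Sigma(y,U,r)$ be admissible, with $\mathcal E(\Sigma)\le4L$. Let $\Sigma'\subset\mathbb B_U(y,r/4)$ be a disc with normal $U'$. If $U'^0,V^0\le L^{11}$, then $\mathcal E(\Sigma',V)\le\mathcal E(\Sigma,V)+\varepsilon'$.*

PROOF. Use the frame $U$, centered at $y$. The hyperplane of $\Sigma'$ is the graph of an affine function of $x$. Truncate this function so that it lies between $\pm(r-|x|)/2$. The new graph over $|x|\le r$ is spacelike, contains $\Sigma'$, and has the same boundary as $\Sigma$. By (3.2) and (3.4), the fluxes of $T^\mu_\nu[G]V^\nu$ through the graph and through $\Sigma$ differ by $\varepsilon'$. By (3.5), on both surfaces the flux density is $1+\varepsilon'$ times that of $T^\mu_\nu[m]V^\nu$, which is nonnegative. Finally, $\mathcal E(\Sigma,V)\le CL^C$. $\square$

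The next lemma says that energy concentrated at one point travels radially at the speed of light. Put $\omega(t,x)=\pm x/\max(|t|,|x|)$, with the plus sign for $t\ge0$ and the minus sign for $t<0$.

LEMMA 3.3 (Radial propagation). *Suppose that, in a frame with $U^0\le L^{11}$ and after a translation and a dilation, $u$ is defined for $|t|\le1$, $|x|\le6$. Assume that*

$$\sup_{|t|\le1}\int_{|x|\le6}e\,dx\le2\mathcal E,\qquad\int_{|x|\le6}|x|\,e(0,x)\,dx\le\beta\mathcal E,$$

*where $L^{-2}\le\mathcal E\le2L$ and $L^{-68}\le\beta\le1$. Then, for $|t|\le1$,*

$$\int_{|x|\le2}\max(|t|,|x|)\,(e-\omega\cdot\mathbf p)\,dx\le C\beta^{1/4}\mathcal E.$$

PROOF. By time reversal, let $t\ge0$. When (3.4) is integrated against the fixed Lipschitz weights below, replacing $G$ by $m$ and $h$ by $0$ causes an error $\varepsilon'\le\beta\mathcal E$.

The weight $\chi_0=\min\{(|x|-t)_+,(6-t-|x|)_+\}$ satisfies $\partial_t\chi_0+|\nabla\chi_0|\le0$. The energy identity therefore gives

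$$\int_{|x|\le3}(|x|-t)_+\,e\,dx\le2\beta\mathcal E.\tag{3.6}$$

In particular, the energy in $\mathcal A=\{2\le|x|\le3\}$ is at most $2\beta\mathcal E$ for $0\le t\le1$.

Let $\bar u$ be the mean of $u(0,\cdot)$ over $\mathcal A$, and put $w=u-\bar u$. Then $\bar u^6\le C\beta\mathcal E$. Fix a smooth cutoff $0\le\chi(x)\le1$, equal to one for $|x|\le2$ and supported in $|x|<3$. Poincaré's inequality on $\mathcal A$, integration in time, and the inequality $\|\chi w\|_{L^2}\le\frac23\|x\cdot\nabla(\chi w)\|_{L^2}$ yield

$$\int_{\mathcal A}w(t)^2\,dx+\int_{|x|\le3}w(0)^2\,dx\le C\beta\mathcal E.$$

Consider $I(t)=\int\chi\,(te-x\cdot\mathbf p+w\,\partial_tu)\,dx$. We have $I(0)\le C\beta^{1/2}\mathcal E$. In the identity for $I(t)-I(0)$, the terms containing $\nabla\chi$ are supported in $\mathcal A$ and contribute $O(\beta\mathcal E)$. The remaining integrand is $\chi$ times

$$e-\operatorname{tr}S+(\partial_tu)^2-|\nabla u|^2-u^5w=-\tfrac13u^6+\bar uu^5\le C\bar u^6.$$

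Hence $I(t)\le C\beta^{1/2}\mathcal E$. By (3.6), the nonnegative quantity $Z(t)=\int\chi\{\max(t,|x|)e-x\cdot\mathbf p\}\,dx$ satisfies

$$Z(t)+\frac12\frac d{dt}\int\chi w^2\,dx\le C\beta^{1/2}\mathcal E.$$

Integrating gives $\int\chi w^2\le C\beta^{1/2}\mathcal E$, so that $|\int\chi w\,\partial_tu|\le C\beta^{1/4}\mathcal E$. The displayed inequality now bounds $Z(t)$ as required. $\square$

PROOF OF PROPOSITION 3.1. We choose in turn a small $\delta>0$, a large exponent $N\ge408$, then $K\ge3N+101$, and finally $L_0$. The constants $c,C$ do not depend on these choices. Suppose that $J>L^K$.

*Step* 1. *An extremal disc.* For an admissible disc $\Sigma=\Sigma(y,U,r)$, put

$$n(\Sigma)=\#\{j:y_j\in\mathbb B_U(y,r/1000)\},\qquad\bar{\mathcal E}(\Sigma)=\max\{\mathcal E(\Sigma),L^{-2}\}.$$

Choose $\Sigma$ for which $n(\Sigma)/\bar{\mathcal E}(\Sigma)^N$ is at least half of its supremum. Write $n=n(\Sigma)$, $\mathcal E=\bar{\mathcal E}(\Sigma)$ and $\gamma=U^0$. Every admissible $\Sigma'$ satisfies

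$$\bar{\mathcal E}(\Sigma')\ge\{n(\Sigma')/(2n)\}^{1/N}\mathcal E.\tag{3.7}$$

Taking for $\Sigma'$ the unit disc at $t=0$, we find $\mathcal E\le2L$ and $n\ge\frac12JL^{-3N}\ge L^{100}$.

Two of the $n$ points are therefore within $CrL^{-25}$ of each other in the frame $U$. For one of them $\ell_j\le CrL^{-14}$, and so $\mathbb B(y_j,\ell_j)\subset\mathbb B_U(y,r/4)$. By (3.3), some section of $\mathbb B(y_j,\ell_j)$ at constant original time has $\int u^6dx\ge1/(2L)$. Lemma 3.2 and (3.5) give $\mathcal E(\Sigma)\ge\gamma/(13L)$. Thus

$$\mathcal E=\mathcal E(\Sigma)\ge1/(13L),\qquad\gamma\le26L^2.\tag{3.8}$$

*Step* 2. *Choice of a scale.* From now on we work in the frame $U$. Let $\mathcal Y$ be the set of the $n$ points. By Lemma 3.2, every disc in $\mathbb B_U(y,r/4)$ with normal $U$ has energy at most $(1+\delta)\mathcal E$.

Let $r_0\in(0,r/1000]$ be the least radius of a ball containing at least $n/2$ points of $\mathcal Y$. Subdividing that ball, we find $y_*\in\mathcal Y$ with at least $c\delta^4n$ points of $\mathcal Y$ within distance $\delta r_0/1000$. If $N$ is large in terms of $\delta$, (3.7) gives

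$$\mathcal E(\Sigma(y_*,U,\delta r_0))\ge(1-\delta)\mathcal E.$$

Move the origin to $y_*$. For $k\ge0$, let $r_k=2^{k+1}r_0$, and let $\theta_kn$ be the number of points of $\mathcal Y$ in the shell $r_k/4<|y|\le r_k/2$. The minimality of $r_0$ implies $\sum\theta_k\ge\frac12$. Consider only those $k$ with $\theta_k>0$. For them $r_k<r/125$, so the energy bound $(1+\delta)\mathcal E$ applies to all time sections of the cylinder $|t|\le r_k$, $|x|\le6r_k$. Put

$$\beta_k=\mathcal E^{-1}\int_{|x|\le6r_k}\frac{|x|}{r_k}\,e(0,x)\,dx.$$

The sum of these weights is at most $\delta$ for $|x|\le\delta r_0$. It is at most $12$ on the rest of its support, which carries energy at most $2\delta\mathcal E$. Hence $\sum\beta_k\le26\delta$, and some $k$ satisfies $\beta_k\le52\delta\theta_k$.

Fix this $k$, dilate so that $r_k=1$, and define $\lambda>0$ by $\lambda^4=\max\{52\delta\theta_k,L^{-68}\}$. Then $\lambda\le(52\delta)^{1/4}\le\frac18$. By Lemma 3.3, for each $t$,

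$$\int_{\{x:\ 1/8\le|(t,x)|\le1\}}(e-\omega\cdot\mathbf p)\,dx\le C\lambda\mathcal E.\tag{3.9}$$

*Step* 3. *The shell contains many points.* Let $y_j\in\mathcal Y$ lie in the shell. Comparing it with $y_*$ in (3.3), we get $\ell_j\le\gamma$. Put $s=\ell_j/(16\gamma^2)$. The ball of radius $s$ about $y_j$ in the original frame is contained in $\mathbb B_U(y_j,2\gamma s)$, and $2\gamma s\le\frac18$. Boosts preserve volume and $e-\omega\cdot\mathbf p\ge u^6/6$, so (3.3) and (3.9) give

$$L^{-1}s\,(16\gamma^2)^{-3}\le C\gamma s\lambda\mathcal E.$$

By (3.8), $\lambda\ge cL^{-16}>L^{-17}$. Therefore $\lambda^4=52\delta\theta_k\le\theta_k$.

*Step* 4. *A better disc.* Subdividing the shell, we find a point $y'$ in it with at least $c\lambda^8\theta_kn\ge c\lambda^{12}n$ points of $\mathcal Y$ within distance $10^{-5}\lambda^2$. Let $V$ be the unit vector $\gamma'(1,(1-\lambda)\omega(y'))$. Then $\gamma'\le\lambda^{-1/2}$, and in the original frame $V^0\le2\gamma\gamma'\le L^{11}$.

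On $\Sigma_1=\Sigma(y',U,\lambda)$ we have $|\omega-\omega(y')|\le C\lambda$. Thus (3.9) implies $\mathcal E(\Sigma_1,V)\le C\lambda^{1/2}\mathcal E$. The ball of the disc $\Sigma'=\Sigma(y',V,\lambda^{3/2}/8)$ lies in $\mathbb B_U(y',\lambda/4)$. Hence $\Sigma'$ is admissible, and Lemma 3.2 gives $\mathcal E(\Sigma')\le C\lambda^{1/2}\mathcal E$. Also $n(\Sigma')\ge c\lambda^{12}n$ and $L^{-2}\le13\lambda^{1/17}\mathcal E$. Now (3.7) yields

$$c\lambda^{12/N}\le C\lambda^{1/17}.$$

Since $12/N\le1/34$ and $\lambda^4\le52\delta$, this is impossible for small $\delta$. $\square$

**4. A polynomial Strichartz estimate.** Let $H=L^2(\mathcal D)$, with norm $\|\cdot\|$, and let $\|\cdot\|_q$ be the $L^q(\mathcal D)$-norm. On $\mathcal H=H_0^1\times H$ we use the norm $\|(u;v)\|_{\mathcal H}^2=\|\nabla u\|^2+\|v\|^2$. Write $\phi_t=(u(t);\partial_tu(t))$. Let $X(I)$ be the space of functions with $\phi\in C(I;\mathcal H)$ and

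$$\|u\|_{X(I)}=\sup_I\|\phi_t\|_{\mathcal H}+\|u\|_{L^4(I;L^{12})}<\infty.$$

This norm dominates that of $L^5L^{10}$, because $\|u\|_{10}^5\le\|u\|_6\|u\|_{12}^4$. Constants may now depend on $\mathcal D$. We use two known results.

- By [4] (see also [12], Section 2), for $\alpha\ge0$ the Dirichlet solution of $\partial_t^2u+2\alpha\partial_tu-\Delta u=h$ satisfies
$$\|u\|_{X([0,T])}\le C_T(\|\phi_0\|_{\mathcal H}+\|h\|_{L^1L^2}).\tag{4.1}$$
- By [8], for all data in $\mathcal H$ the equation $\partial_t^2u-\Delta u+u^5=0$ has a unique global solution with $\phi\in C(\mathbf R;\mathcal H)$ and $u\in L^5_{\rm loc}L^{10}$. Its energy is conserved.

THEOREM 4.1. *There is an absolute constant $a\ge1$ such that, if $|I|\le1$ and $u\in X(I)$ solves $\partial_t^2u-\Delta u+u^5=h$, then*

$$\|u\|_{L^5(I;L^{10})}\le C\Big(1+\sup_I\|\phi_t\|_{\mathcal H}+\|h\|_{L^1(I;L^2)}\Big)^a.$$

PROOF. *Step* 1. *Reduction.* Let $I\subset[0,1]$, and let $R$ be the quantity in parentheses. Put $M=\lceil CR^3\rceil$ with $C$ large, $L=M^{133}$ and $\tau=L^{-K}M^{-3}$.

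Split $I$ into at most $1+2R/\tau$ intervals on which $\|h\|_{L^1L^2}\le\tau/2$. Extend $u$ from any one of them to all times by solving the unforced equation. The extension has $\|\phi_t\|_{\mathcal H}\le M/2$. Project it onto finitely many Dirichlet eigenfunctions and mollify in time. By (4.1) these approximations converge in $X$ on bounded intervals, so their forces converge in $L^1L^2$.

It therefore suffices to prove $\|u\|_{L^5([0,1];L^{10})}\le M^C$, with an absolute exponent, when $u$ is smooth on $[-1,2]\times\bar{\mathcal D}$ and satisfies $\|\phi_t\|_{\mathcal H}\le M$ and $\|h\|_{L^1L^2}\le\tau$ there.

*Step* 2. *Concentration points.* Let $I_1,\dots,I_J\subset[0,1]$ be nonoverlapping intervals with $\|u\|_{L^5(I_j;L^{10})}=1$. We must bound $J$. By (4.1), $\|u\|_{L^4(I_j;L^{12})}\le CM$. By averaging, there is $t\in I_j$ at which $\mu=\|u(t)\|_{10}^5$ satisfies

$$\mu\ge1/(2|I_j|),\qquad\|u(t)\|_{12}^4\le CM^4\mu.$$

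Extend $u$ by zero in space, and let $u_l$ be the function obtained by averaging $u(t)$ over the cubes of a grid of side $l$. Poincaré's inequality and interpolation between $L^2$ and $L^{12}$ give

$$\|u(t)-u_l\|_{10}\le CM(l\mu)^{1/25}\mu^{1/5}.$$

For $l=cM^{-25}/\mu\le|I_j|$, it follows that $\|u_l\|_{10}\ge\frac12\mu^{1/5}$. Since $\|u_l\|_{10}^{10}\le CM^6\|u_l\|_\infty^4$, the mean of $u(t)$ over some grid cube has modulus at least $cM^{-14}l^{-1/2}$.

The time derivative of this mean is at most $Ml^{-3/2}$ in modulus. Put $\ell_j=M^{-16}l$. On a subinterval of $I_j$ of length $3\ell_j$, the integral of $u^6$ over the cube thus stays above $cM^{-84}$. Take the middle third of this subinterval, and divide the cube into $M^{48}$ equal cubes. We obtain a space-time cube of side $\ell_j$ on which $\int u^6\,dy\ge cM^{-132}\ell_j$.

Bisect this cube repeatedly, each time keeping one of the sixteen subcubes with the largest integral. The cubes shrink to a point $y_j=(t_j,x_j)\in I_j\times\bar{\mathcal D}$, and

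$$\ell_j\le|t_i-t_j|\quad(i\ne j),\qquad\int_{\mathbb B(y_j,s)}u^6\,dy\ge cM^{-132}s^4\ell_j^{-3}\quad(s\le\ell_j).\tag{4.2}$$

*Step* 3. *Reflection.* Near $\partial\mathcal D$ use boundary normal coordinates. In them $\Delta=\partial_ig^{ij}\partial_j$ plus first-order terms, with $g^{33}=1$ and $g^{13}=g^{23}=0$. As in [4], extend $u$ oddly and $g^{ij}$ evenly across $x_3=0$. Then $u\in C^{1,1}$ solves (3.1) with $G=\operatorname{diag}(1,-g^{ij})$ Lipschitz, and with a force bounded by the reflection of $|h|+C|\nabla u|$. Away from the boundary keep the Cartesian coordinates.

Given $y_0\in[0,1]\times\bar{\mathcal D}$, make a linear change of the space variables so that $G(y_0)=m$. All these charts are uniformly bi-Lipschitz. On a spatial ball of radius $s$, the function $|\partial u|+s^{-1}|u|+s^{-3/2}$ has $L^2$-norm at most $CM$. Hence (3.2) holds on $\mathbb B(y_0,\tau)$ with $\varepsilon=C\tau M^2\le L^{-K}$. The energy there is at most $CM^6\le L$.

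If $\mathbb B(y_0,\tau/1000)$ contains at least two of the $y_j$, then those points have $\ell_j\le\tau/500$ and satisfy (3.3), by (4.2). After a dilation, Proposition 3.1 shows that there are at most $L^K$ of them. A covering argument gives $J\le C\tau^{-4}L^K$. $\square$

**5. Global solutions.** Let $A=-\Delta$, with Dirichlet eigenvalues $\lambda_j$ and orthonormal eigenfunctions $\varphi_j$. Put $F(s)=\int_0^sf$. We impose the following Conditions A:

(A1) $f(s)=\kappa s^5+g(s)$, where $\kappa\ge0$, $g\in C^1(\mathbf R)$, $g(0)=0$ and $|g'(s)|\le C(1+|s|^{p-1})$ for some $1\le p<5$.

(A2) $F(s)\ge-C$ and $sf(s)\ge cF(s)-\frac12\lambda_1s^2-C$ for some $c,C>0$.

(A3) $B$ belongs to a fixed set $\mathcal B$ of operators on $H$ that is compact in the Hilbert–Schmidt norm.

Condition (A2) follows from (A1) when $\kappa>0$. In (A3) one may take $\mathcal B=\{B\}$. We allow a family so that the required number of forced modes can be fixed before $B$ is chosen. In this section and the next, all constants are uniform over $\mathcal B$.

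Let $z^s$ solve (1.1) with $f=0$ and zero data at time $s$, and put

$$Z_s=\|z^s\|_{X([s,s+1])}+\|z^s\|_{L^{12}([s,s+1]\times\mathcal D)}.$$

Then

$$\|Z_s\|_{L^q(\Omega)}\le C\sqrt q\,\|B\|_{\rm HS},\qquad q\ge1.\tag{5.1}$$

Indeed, let $w_j$ be the free damped wave with data $(0;B\varphi_j)$. The Gaussian variable $z^s(t,x)$ has variance at most $\sum_j\int_0^1w_j(r,x)^2dr$. By Minkowski's inequality and (4.1), this function has $L^6(\mathcal D)$-norm at most $C\|B\|_{\rm HS}^2$. This bounds the $L^{12}$ part of $Z_s$, and the energy part is the usual maximal inequality. The factor $\sqrt q$ comes from the equivalence of Gaussian moments.

Next we record two stability estimates. Let $u,u'\in X(I)$, $I=[s,s+T]$, solve (1.1) with operators $B,B'$ and possibly a common additional force. Let $\zeta$ be the difference of their stochastic convolutions from time $s$, and put $Y=\int_I(1+\|u\|_{12}^4+\|u'\|_{12}^4)\,dt$. Multiplication by an $L^3$ function maps $H_0^1$ to $H$ and $H$ to $H^{-1}$. Hence Gronwall's lemma and (4.1) give

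$$\|u-u'\|_{X(I)}\le C_Te^{CY}\big(\|\phi_s-\phi_s'\|_{\mathcal H}+\|\zeta\|_{X(I)}\big),\tag{5.2}$$

$$\sup_I\|\phi_t-\phi_t'\|_{H\times H^{-1}}\le C_Te^{CY}\big(\|\phi_s-\phi_s'\|_{H\times H^{-1}}+\|\zeta\|_{X(I)}\big).\tag{5.3}$$

Following the idea of the pseudo energy in [9], define

$$\mathcal V(u;v)=C_0+\tfrac12\|v+\alpha u\|^2+\tfrac12\alpha^2\|u\|^2+\tfrac12\|\nabla u\|^2+\int_{\mathcal D}F(u)\,dx,$$

where $C_0$ is so large that $1+c\|\xi\|_{\mathcal H}^2\le\mathcal V(\xi)\le C(1+\|\xi\|_{\mathcal H}^6)$.

THEOREM 5.1. *Under Conditions* A, *for each $\xi\in\mathcal H$ equation* (1.1) *has a unique adapted solution with $\phi_0=\xi$ and paths in $X([0,T])$ for all $T$. The solutions form a Feller process. Moreover, there are $\eta,c>0$ and $b\ge1$ such that, for all $t,k\ge0$ and $q\ge1$,*

$$Ee^{\eta\mathcal V(\phi_t)}\le e^{-t}e^{\eta\mathcal V(\xi)}+C,\qquad E\mathcal V(\phi_t)^q\le e^{-ct}\mathcal V(\xi)^q+C_q,\tag{5.4}$$

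*and the variables $Y_k=\int_k^{k+1}(1+\|u\|_{12}^4)\,dt$ satisfy*

$$\|Y_k\|_{L^q(\Omega)}\le C(q+\mathcal V(\xi))^b.\tag{5.5}$$

PROOF. *Step* 1. *Local solutions.* With all norms on the right taken in $L^5(I;L^{10})$,

$$\|f(u)-f(u')\|_{L^1(I;L^2)}\le C\big(|I|^{4/5}+\|u\|^4+\|u'\|^4\big)\|u-u'\|.$$

By (4.1) and (5.1), the contraction principle gives a unique adapted solution up to a maximal time $T_*$. If $T_*<\infty$, its $L^5L^{10}$-norm on $[0,T_*)$ is infinite. Otherwise $f(u)\in L^1L^2$, and the solution could be continued.

*Step* 2. *Energy.* Before $T_*$ we have $f(u)\in L^1_{\rm loc}L^2$. Thus $\frac d{dt}\int F(u)=(f(u),\partial_tu)$, and Itô's formula for the quadratic part of $\mathcal V$ follows by finite-dimensional projection. We obtain

$$d\mathcal V=\big\{-\alpha\|\phi_t\|_{\mathcal H}^2-\alpha(f(u),u)+\tfrac12\|B\|_{\rm HS}^2\big\}dt+(\partial_tu+\alpha u,B\,dW).\tag{5.6}$$

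By (A2) the drift is at most $C-c\mathcal V$. The quadratic variation grows at a rate of at most $C\mathcal V$. So the drift of $\mathcal V^q$ is at most $C_q-c\mathcal V^q$. For small $\eta$, the drift of $\Psi=e^{\eta\mathcal V}$ is at most

$$(C-c\mathcal V)\Psi\le C'-\Psi.\tag{5.7}$$

By optional stopping, $\mathcal V$ is almost surely bounded on $[0,T\wedge T_*)$ for each $T$.

*Step* 3. *Global solutions.* Let $I$ be a compact subinterval of $[k,k+1]\cap[0,T_*)$, and put $R=2+\sup_I\|\phi_t\|_{\mathcal H}+Z_k$. The function $w=u-z^k$ solves

$$\partial_t^2w-\Delta w+\kappa w^5=h:=-2\alpha\partial_tw+\kappa(w^5-u^5)-g(u).$$

On a subinterval of length at most $\tau$, let $S=\|w\|_{L^5L^{10}}$. Hölder's inequality gives

$$\|h\|_{L^1L^2}\le C\tau^\sigma(R+S)^5,\qquad\sigma=\min\{7/60,\ 1-p/5\}.$$

If $\|h\|_{L^1L^2}\le1$, then $S\le C_1R^a$. This follows from Theorem 4.1 applied to $\kappa^{1/4}w$, or from (4.1) if $\kappa=0$. For $\tau=cR^{-5a/\sigma}$, the bound $S\le2C_1R^a$ therefore implies $S\le C_1R^a$. By continuity in the endpoint, the latter bound holds. Summing over subintervals and using (4.1), we find

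$$\|u\|_{X(I)}^4\le CR^b\tag{5.8}$$

for some $b$. Thus $T_*=\infty$, and Step 2 gives (5.4).

Optional stopping on $[k,k+1]$ also gives $P\{\sup_{[k,k+1]}\mathcal V>r\}\le Ce^{\eta(\mathcal V(\xi)-r)}$. Together with (5.1) and (5.8), this proves (5.5). The Markov property follows from uniqueness, and the Feller property from (5.2) and (5.5). $\square$

REMARK. Steps 1 and 3 are pathwise. They remain valid with an additional force that is a bounded linear function of $u$ plus a given locally bounded $H$-valued function. For such equations too, a solution continues as long as its energy stays bounded.

**6. Time averages of large values.** For $M\ge1$, put $\Theta_M(u)=\|(|u|-M)_+\|_{12}^4$.

LEMMA 6.1. *For all $R,\epsilon>0$ there are an integer $T$ and a level $M$ such that $E\int_T^{T+1}\Theta_M(u)\,dt\le\epsilon$ whenever $\mathcal V(\xi)\le R$ and $B\in\mathcal B$.*

PROOF. Fix $T$. Let $\iota(T)$ be the limit, as $M\to\infty$, of the supremum of these expectations. We show that $\iota(T)\to0$ as $T\to\infty$. Choose $M_n\to\infty$, $\xi_n$ and $B_n$ along which $\iota(T)$ is attained. We may assume that $\xi_n\to\xi$ weakly in $\mathcal H$ and $B_n\to B$ in the Hilbert–Schmidt norm. Let $u^n,u$ be the corresponding solutions.

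By (5.3) and (5.5), $\phi_t^n\to\phi_t$ in probability in $H\times H^{-1}$. In view of (5.4), $\phi_t^n\to\phi_t$ weakly in $L^2(\Omega;\mathcal H)$. Also $u^n(t)\to u(t)$ strongly in $L^q(\Omega\times\mathcal D)$ for $q<6$, and weakly for $q=6$. Equation (5.6) gives

$$E\mathcal V(\phi_T)=e^{-2\alpha T}\mathcal V(\xi)+\int_0^Te^{-2\alpha(T-t)}E\,\Gamma(\phi_t)\,dt,$$

where

$$\Gamma(u;v)=2\alpha C_0+\tfrac12\|B\|_{\rm HS}^2+2\alpha^2(u,v)+2\alpha^3\|u\|^2+\alpha\int(2F(u)-uf(u))\,dx.$$

The same identity holds for $u^n$. The critical term of $\Gamma$ is $-\frac23\alpha\kappa\|u\|_6^6$, whose expectation is upper semicontinuous along the sequence. The expectations of the other terms converge. Fatou's lemma yields

$$\limsup E\mathcal V(\phi_T^n)\le E\mathcal V(\phi_T)+Re^{-2\alpha T}.$$

Now $\mathcal V$ equals $\frac12\|\phi\|_{\mathcal H}^2+\frac\kappa6\|u\|_6^6$ plus terms whose expectations converge. By weak convergence,

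$$\limsup E\|\phi_T^n-\phi_T\|_{\mathcal H}^2\le2Re^{-2\alpha T}.$$

We have $\Theta_M(u^n)\le8\Theta_M(u)+8\|u^n-u\|_{12}^4$. The first term contributes nothing in the limit, by dominated convergence. For the second, let $Y$ be as in (5.2) on $[T,T+1]$, and fix $r>0$. By (5.5), the event $\{Y>r\}$ contributes at most $C_R/r$, uniformly in $T$. On its complement $\|u^n-u\|_{L^4L^{12}}^4\le C_r\|u^n-u\|_X$, and (5.2) applies. Hence

$$\iota(T)\le C_R/r+C_{R,r}e^{-\alpha T}.$$

Let $T\to\infty$ and then $r\to\infty$. $\square$

We distinguish three cases, each with its own function $\Theta=\Theta(t,u)$.

- *Case* 1 (general $f$): $\Theta=\Theta_M(u)$, with $M$ constant.
- *Case* 2 ($\kappa=0$, $p\le3$): $\Theta=\|(|u|-M)_+\|_6^2$, with $M$ constant.
- *Case* 3 ($\kappa=0$): $\Theta=M^{p-5}\|u\|_{12}^4$, with $M=M(t)=e^{\varsigma t/8}$ for a given $\varsigma>0$.

In each case, splitting the bound for $f'$ at the level $M$ gives

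$$\|f(u)-f(u')\|\le CM^4\|u-u'\|+C\{\Theta(t,u)+\Theta(t,u')\}\|\nabla(u-u')\|,\tag{6.1}$$

with $C$ independent of $M$. For $0<\epsilon\le1\le r$, define

$$\tau_r(u)=\inf\Big\{t:\int_0^t\Theta(s,u(s))\,ds\ge r+\epsilon t\Big\},\qquad\pi_n(r)=\sup_{\|\xi\|_{\mathcal H}\le1}P\{n-1<\tau_r(u)\le n\}.$$

LEMMA 6.2. *Given $\epsilon$, and with a suitable $M$ in Cases* 1 *and* 2, *we have $\pi_n(r)\le C\exp(-cn^\theta)$ for all $n,r\ge1$. Here $\theta=1/(2b+4)$ in Case* 1, *and $\theta=1$ in Cases* 2 *and* 3. *For each $n$, $\pi_n(r)\to0$ as $r\to\infty$.*

PROOF. The last assertion follows from Markov's inequality. Note that $\int_0^n\Theta\,dt\ge\epsilon n$ on the event in question.

*Case* 1. Put $S_k=\int_k^{k+1}\Theta\,dt\le Y_k$ and $U_k=\mathcal V(\phi_k)^{b+1}$. Given $R$, choose $T,M$ by Lemma 6.1 with $\epsilon/4$. The Markov property and (5.5) give

$$E[S_{k+T}\mid\mathcal F_k]\le\epsilon/4+C_1U_k/R.$$

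By (5.4), $E[U_{k+1}\mid\mathcal F_k]\le e^{-c}U_k+C$. Summation gives $\sum_{k<n}U_k\le C_2(n+|\mathcal M_n|)$, where $\mathcal M$ is the martingale with increments $U_{k+1}-E[U_{k+1}\mid\mathcal F_k]$. The constants $C_1,C_2$ do not depend on $R,T,M$, so we may take $R=4C_1C_2/\epsilon$.

The variables $S_{k+T}-E[S_{k+T}\mid\mathcal F_k]$ are martingale differences along each residue class modulo $T+1$. Thus $\int_0^n\Theta\,dt\le\epsilon n/2+\mathcal R_n$, where $\mathcal R_n$ is the sum of $\sum_{k<T}Y_k$ and the absolute values of $T+2$ martingales. By (5.4) and (5.5), their increments have $L^q$-norm at most $Cq^{b+1}$. Burkholder's inequality gives $\|\mathcal R_n\|_{L^q}\le Cq^{b+2}\sqrt n$ for $q\ge2$. Therefore $\pi_n(r)\le(Cq^{b+2}n^{-1/2})^q$. For large $n$, take $q=cn^\theta$.

*Case* 2. Here $\Theta\le\min\{C\mathcal V,M^{-2}\|u\|_{12}^4\}$. By (5.7), for large $R$ the drift of $1+e^{-\eta R}\Psi$, divided by that function, is at most $Ce^{-\eta R}-c\mathcal V1_{\{\mathcal V>R\}}$. Consequently

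$$E\exp\Big(c\int_0^n\mathcal V1_{\{\mathcal V>R\}}dt\Big)\le C\exp(Ce^{-\eta R}n).$$

For large $R$, it follows that $\int_0^n\Theta1_{\{\mathcal V>R\}}dt\ge\epsilon n/2$ has exponentially small probability.

The variables $\int_k^{k+1}\Theta1_{\{\mathcal V\le R\}}dt$ are bounded by $CR$. Their conditional means given $\mathcal F_k$ are at most $C_RM^{-2}$, by (5.5) and the strong Markov property at the first $t\ge k$ with $\mathcal V\le R$. Choose $M$ so that this is at most $\epsilon/4$, and apply the Azuma–Hoeffding inequality.

*Case* 3. For $n\ge4$, the event implies $\int_{n/2}^n\Theta\,dt\ge\epsilon$. By (5.5), this integral has expectation at most $Ce^{-cn}$. $\square$

**7. Stability under feedback.** Let $\Lambda(t)=\Lambda_0e^{\varsigma t}$, with $\varsigma=0$ in Cases 1 and 2. Put

$$Q_t=(\Lambda(t)-A)_+,\qquad A_t=A+Q_t=\max(A,\Lambda(t)),$$

$$\mathcal N(w)=\tfrac12\|\partial_tw+\alpha w\|^2+\tfrac12\alpha^2\|w\|^2+\tfrac12(A_tw,w).$$

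If $\partial_t^2w+2\alpha\partial_tw+A_tw=h$, then

$$\mathcal N'=-\alpha\{\|\partial_tw\|^2+(A_tw,w)\}+\tfrac12(\dot Q_tw,w)+(h,\partial_tw+\alpha w).\tag{7.1}$$

For $\Lambda_0\ge3\alpha^2$, the expression in braces is at least $\mathcal N$. Also $\dot Q_t\le\varsigma A_t$ and $\|w\|^2\le2\mathcal N/\Lambda$. For $w=u'-u$ and $h=f(u)-f(u')$, (6.1) therefore gives

$$\mathcal N'\le\big\{-\alpha+\varsigma+C_*M^4\Lambda^{-1/2}+C_*\Theta(t,u)+C_*\Theta(t,u')\big\}\mathcal N,\tag{7.2}$$

where $C_*\ge\alpha$ depends only on $\mathcal D,\alpha,f$.

We now fix the parameters. Take $\epsilon=\alpha/(8C_*)$, and take $M$ from Lemma 6.2. Conditions A imply $sf(s)\ge-K_1s^2$ for some $K_1>0$. Choose

$$\Lambda_0=\max\{3\alpha^2,\ 2K_1,\ (4C_*M(0)^4/\alpha)^2\}.$$

This number depends only on $\mathcal D,\alpha,f,\mathcal B$ and the case considered. Corresponding to the three cases, we have Conditions B:

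(B1) The range of $B$ contains every $\varphi_j$ with $\lambda_j\le\Lambda_0$.

(B2) $\kappa=0$, $p\le3$, and the range of $B$ contains every $\varphi_j$ with $\lambda_j\le\Lambda_0$.

(B3) $\kappa=0$, and there are $C,m\ge0$ such that each $\varphi_j$ equals $Bk_j$ for some $k_j$ with $\|k_j\|\le C\lambda_j^m$.

Under (B3) we set $\varsigma=\alpha/(16(m+2))$. From now on one of Conditions B is assumed, and constants may depend on $B$. By Weyl's law, in all three cases $B$ has a right inverse on the ranges of the $Q_t$ such that

$$\|B^{-1}Q_t\|\le Ce^{\alpha t/16}.\tag{7.3}$$

Let $P_t(\xi;\cdot)$ be the transition probability and $P_t$ the semigroup. Call $\psi:\mathcal H\to[-1,1]$ a *test function* if it is 1-Lipschitz. For such $\psi$ and $0<\beta\le1$, put

$$\psi_n=P_n\psi,\qquad\omega_n=\sup_{\xi,\xi'}\frac{|\psi_n(\xi)-\psi_n(\xi')|}{2+\beta\mathcal V(\xi)+\beta\mathcal V(\xi')}\le1.$$

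LEMMA 7.1 (Nearby initial states). *There are $d\in(0,1)$ and numbers $0\le a_k\le C\exp(-ck^\theta)$ with $\sum a_k\le\frac16$, such that*

$$\Delta_n:=\sup_{\|\xi\|_{\mathcal H},\|\xi'\|_{\mathcal H}\le d}|\psi_n(\xi)-\psi_n(\xi')|\le Ce^{-\alpha n/8}+\sum_{k=1}^na_k\omega_{n-k}.$$

*None of these constants depends on $\psi$ or $\beta$.*

PROOF. Let $u$ start from $\xi$. Let $u'$ start from $\xi'$ and solve (1.1) with the additional force $-Q_t(u'-u)$ until the time $\sigma=\tau_r(u)\wedge\tau_r(u')$, and without it afterward. By (7.2),

$$\|\phi_t'-\phi_t\|_{\mathcal H}\le C_rd\,e^{-\alpha t/8},\qquad t\le\sigma.\tag{7.4}$$

In particular, $u'$ is global by the remark in Section 5. Set

$$\zeta(t)=1_{\{t<\sigma\}}B^{-1}Q_t(u'-u),\qquad\rho_t=\exp\Big\{\int_0^t(\zeta,dW)-\frac12\int_0^t\|\zeta\|^2ds\Big\}.$$

By (7.3) and (7.4), $\|\zeta(t)\|\le C_rde^{-\alpha t/16}$. If $d$ is small in terms of $r$, then

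$$E\rho_t^2\le2,\qquad\|\rho_k-\rho_{k-1}\|_{L^2(\Omega)}\le C_rde^{-\alpha k/16}.$$

By Girsanov's theorem, under $\rho_nP$ the process $u'$ on $[0,n]$ has the law of the solution of (1.1) starting from $\xi'$. Thus

$$\psi_n(\xi')-\psi_n(\xi)=E[(\rho_n-1)\psi(\phi_n)]+E[\rho_n\{\psi(\phi_n')-\psi(\phi_n)\}].$$

The first term equals

$$\sum_{k=1}^nE[(\rho_k-\rho_{k-1})\{\psi_{n-k}(\phi_k)-\psi_{n-k}(0)\}].$$

By (5.4), its modulus is at most $\sum_kC_rde^{-\alpha k/16}\omega_{n-k}$.

In the second term, the event $\{\sigma>n\}$ contributes at most $C_re^{-\alpha n/8}$. On $\Omega_k=\{k-1<\sigma\le k\}$, $k\le n$, we have $\rho_n=\rho_k$, and both processes solve (1.1) after time $k$. So $\Omega_k$ contributes

$$E[\rho_k1_{\Omega_k}\{\psi_{n-k}(\phi_k')-\psi_{n-k}(\phi_k)\}].$$

Under $\rho_kP$, the event $\Omega_k$ has probability at most $\pi_k(r)+(2\pi_k(r))^{1/2}$, and $\mathcal V(\phi_k),\mathcal V(\phi_k')$ have second moments bounded independently of $k$ and $r$. The contribution is therefore at most $C\pi_k(r)^{1/4}\omega_{n-k}$.

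Take $a_k=C\pi_k(r)^{1/4}+C_rde^{-\alpha k/16}$. By Lemma 6.2, we get $\sum a_k\le\frac16$ on choosing first $r$ large and then $d$ small. $\square$

LEMMA 7.2 (Accessibility of the origin). *For $R>0$, $0<d<1$ and all sufficiently large $T$,*

$$\inf_{\mathcal V(\xi)\le R}P_T(\xi;\{\|\cdot\|_{\mathcal H}\le d\})>0.$$

PROOF. Let $w$ solve $\partial_t^2w+2\alpha\partial_tw+A_0w+f(w)=0$ with data $\xi$. Define $\mathcal N$ using $A_0$, and put $\mathcal W=\mathcal N(w)+\int F(w)\,dx$. Since $\Lambda_0\ge2K_1$, (7.1) and (A1) give

$$\tfrac12\mathcal N\le\mathcal W\le C(\mathcal N+\mathcal N^3),\qquad\mathcal W'\le-\tfrac12\alpha\mathcal N.$$

Hence $w$ is global and tends to zero in $\mathcal H$, uniformly for $\mathcal V(\xi)\le R$. For large $T$, its state at time $T$ has norm at most $d/2$. By (5.8), $w$ is uniformly bounded in $X([0,T])$.

Let $\hat u$ solve (1.1) with data $\xi$ and the additional deterministic force $-Q_0w$. By (5.2) and a continuity argument, there is $\epsilon_1>0$, independent of $\xi$, such that $\|z^0\|_{X([0,T])}\le\epsilon_1$ implies $\|\hat u-w\|_{X([0,T])}\le d/2$. This event has a probability $\varpi>0$, since $z^0$ is a centered Gaussian variable in a separable Banach space.

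The shift $B^{-1}Q_0w$ is uniformly bounded in $L^2(0,T;H)$. The Cameron–Martin formula and the Cauchy–Schwarz inequality give the lower bound $\varpi^2\exp(-\int_0^T\|B^{-1}Q_0w\|^2dt)$. $\square$

**8. Invariant measures.** We can now prove the main result.

THEOREM 8.1 (Invariant measure and mixing). *Let $\alpha>0$, and assume Conditions* A *and one of Conditions* B. *Then* (1.1) *has a unique invariant probability measure $\mu$ on $\mathcal H$, and $\int e^{\eta\mathcal V}d\mu<\infty$. There are $C,\nu>0$ such that*

$$\Big|\int_{\mathcal H}\psi(\xi')\,P_t(\xi;d\xi')-\int_{\mathcal H}\psi\,d\mu\Big|\le C\,\mathcal V(\xi)\exp(-\nu t^\theta)\tag{8.1}$$

*for all $t\ge0$, all $\xi\in\mathcal H$ and all* 1-*Lipschitz functions $\psi:\mathcal H\to[-1,1]$. Under* (B1), *$\theta\in(0,1)$ depends only on $p$. Under* (B2) *or* (B3), *$\theta=1$.*

PROOF. By (5.4), $P_t\mathcal V\le e^{-ct}\mathcal V+K_0$ for some $K_0\ge1$. Take $d$ from Lemma 7.1. By Lemma 7.2, there are an integer $T$ with $e^{-cT}\le\frac12$ and a number $\delta\in(0,1)$ such that $P_T(\xi;\{\|\cdot\|_{\mathcal H}\le d\})\ge\delta$ whenever $\mathcal V(\xi)\le8K_0$. Put $\beta=\delta/(2K_0)$ and $s=\mathcal V(\xi)+\mathcal V(\xi')$.

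If $s\ge8K_0$, then $\beta s\ge4\delta$, and

$$|\psi_{n+T}(\xi)-\psi_{n+T}(\xi')|\le(2+\tfrac34\beta s)\,\omega_n\le(1-\delta/6)(2+\beta s)\,\omega_n.$$

If $s<8K_0$, split off from each of $P_T(\xi;\cdot)$ and $P_T(\xi';\cdot)$ a part of mass $\delta$ supported in the ball of radius $d$. The same difference is then at most

$$\delta\Delta_n+(2-2\delta+\tfrac12\beta s+2\beta K_0)\,\omega_n\le\delta\Delta_n+(1-\delta/2)(2+\beta s)\,\omega_n.$$

Combining the two cases with Lemma 7.1, we obtain

$$\omega_{n+T}\le(1-\delta/6)\,\omega_n+\frac\delta2\sum_{k=1}^na_k\omega_{n-k}+Ce^{-\alpha n/8}.$$

The coefficients have sum at most $1-\delta/12$. By dominated convergence, there is $\nu\in(0,\alpha/8)$ for which

$$\varrho:=(1-\delta/6)e^{\nu T^\theta}+\frac\delta2\sum_{k\ge1}a_ke^{\nu(k+T)^\theta}<1.$$

Since $t\mapsto t^\theta$ is subadditive, the numbers $x_n=\omega_ne^{\nu n^\theta}$ satisfy $x_{n+T}\le\varrho\max_{j\le n}x_j+C$. They are therefore bounded, uniformly in $\psi$. Using (5.4) for the fractional part of $t$, we get

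$$|P_t\psi(\xi)-P_t\psi(\xi')|\le C\{\mathcal V(\xi)+\mathcal V(\xi')\}e^{-\nu t^\theta}.\tag{8.2}$$

Integration in $\xi'$ against $P_{t'}(\xi;\cdot)$ gives $|P_t\psi(\xi)-P_{t+t'}\psi(\xi)|\le C\mathcal V(\xi)e^{-\nu t^\theta}$ for all $t'\ge0$. Thus $P_t(\xi;\cdot)$ is Cauchy in the bounded Lipschitz metric, which is complete. Its limit $\mu$ satisfies (8.1), and by (8.2) it does not depend on $\xi$.

The Feller property shows that $\mu$ is invariant, and (5.4) gives its exponential moment. If $\mu'$ is any invariant probability measure, then $\int\psi\,d\mu'=\int P_t\psi\,d\mu'\to\int\psi\,d\mu$ for every test function. Hence $\mu'=\mu$. $\square$

**9. Examples.** In both examples $\alpha>0$ is arbitrary.

EXAMPLE 1. Let $f$ be any polynomial of degree five with positive leading coefficient and $f(0)=0$. Fix nonzero numbers $\sigma_j$ with $\sum\sigma_j^2<\infty$, and let $b_j$ be independent Brownian motions. Consider

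$$\partial_t^2u=\Delta u-2\alpha\,\partial_tu-f(u)+\sum_{j=1}^n\sigma_j\dot b_j(t)\varphi_j(x),\qquad1\le n\le\infty.$$

The noise operators for $1\le n\le\infty$ form a compact set, so $\Lambda_0$ does not depend on $n$. Hence (B1) holds for all sufficiently large finite $n$, and for $n=\infty$. For these $n$ the energy-critical equation has a unique invariant measure, and (8.1) holds with some $\theta>0$. If $f$ has degree three instead, (B2) applies and the rate is exponential.

EXAMPLE 2. Let $f(u)=|u|^{p-1}u-\gamma u$, with $1<p<5$ and $\gamma\in\mathbf R$. Let $B=\sigma A^{-m}$, with $\sigma\ne0$ and $m>3/4$. By Weyl's law $B$ is Hilbert–Schmidt, and Conditions A and (B3) hold. Theorem 8.1 gives a unique invariant measure and exponential convergence for every subcritical power, however small the noise and the damping may be.
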